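\documentclass[12pt,a4paper,parskip=half]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{kor}[theorem]{Corollary}
\newtheorem{ddd}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Shv}{\mathrm{Shv}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bm}{\mathbf{m}}
\DeclareMathOperator*{\colim}{colim}

\title{Weakly infinite-dimensional compacta on which sheaves are not stalk-determined}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a weakly infinite-dimensional compactum that lacks property C and carries a non-zero complex of sheaves with vanishing stalks. It is the image of a strongly infinite-dimensional compactum under an open map with zero-dimensional fibres. Hence weak infinite-dimensionality does not pass to preimages under light maps. The construction also shows that property C cannot be tested on covers whose sizes obey any prescribed bound.
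\end{abstract}

\tableofcontents

\section{Introduction}

Alexandroff divided compact metrizable spaces, or \emph{compacta}, into weakly and strongly infinite-dimensional ones. The Hilbert cube is of the second kind. Haver \cite{Hav} and Addis and Gresham \cite{AG} later introduced a covering condition, property C, which implies weak infinite-dimensionality and has better permanence properties. Pol \cite{Pol81} showed that compacta in these classes need not be countable unions of finite-dimensional subspaces.

Weak infinite-dimensionality is the part of property C that concerns covers with two members. Allowing $m$ members gives Fedorchuk's intermediate class of $m$-C-spaces \cite{Fed}. The comparison of these notions leads to the following questions; we refer to \cite{Pol90}, \cite[Ch.~6]{Eng} and \cite{Fed} for background.
\begin{enumerate}
\item[(Q1)] Does every weakly infinite-dimensional compactum have property C?
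\item[(Q2)] Let $Y\to X$ be a map of compacta that is \emph{light}, i.e.\ has zero-dimensional fibres. If $X$ is weakly infinite-dimensional, is $Y$? The analogue for property C is true \cite{HY}.
\item[(Q3)] Does a compactum that is an $m$-C-space for every $m$ have property C?
\end{enumerate}

Our tools resemble those in the characterization of sheaves by Bunke and Volpe \cite{BV}. They regard open subsets as idempotent coalgebras, and they control a sheaf theory on an infinite-dimensional space through localization sequences and finitariness, that is, continuity along cofiltered limits. They also separate what is detected by sections from what is detected by stalks. We build a space on which stalks detect too little. Property C also fails on it, and weak infinite-dimensionality can be arranged along the way.

Our main result answers all three questions in the negative.

\begin{theorem}[Theorem \ref{thm:main}]\label{thm:intro}
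For every sequence $(m_l)_{l\ge 0}$ of integers $m_l\geq 2$ there is a compactum $X$ with the following properties:
\begin{enumerate}
\item every sequence $(\cU_l)_{l\geq0}$ of finite open covers of $X$ with $|\cU_l|\le m_l$ for almost all $l$ is inessential, so $X$ is weakly infinite-dimensional;
\item $\Shv(-,D(\F))$ is not stalk-determined on $X$, so $X$ is not hypercomplete;
\item $X$ does not have property C;
\item $X$ is the image of a strongly infinite-dimensional compactum under an open light map.
\end{enumerate}
\end{theorem}

The last three properties all follow from one cohomological condition.

\begin{prop}[Proposition \ref{prop:criterion}]
Let $X$ be a compactum, and let $u_1,u_2,\dots\in H^2(X;\F)$ be pulled back from complex projective spaces. If $u_1\cdots u_r\neq0$ for all $r$, then $X$ has properties 2, 3 and 4.
\end{prop}

We obtain $X$ from the product of a Hilbert cube and infinitely many projective spaces by deleting countably many open sets. Each deletion makes one finite family of covers inessential on one level set of a function. The deleted pieces are cohomologically iterated suspensions, so certain Steenrod squares vanish on them. This limits the classes that a deletion can kill (Lemma \ref{lem:algebra}). Localization sequences then show that all the deletions attached to one function cost only a bounded amount (Proposition \ref{prop:pattern}).

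The closest earlier work is that of Borst, who announced a negative answer to (Q1) in a preprint \cite{Bor}. We know of no published version and do not use it. If his construction is correct, the priority for (Q1) is his. To our knowledge it does not address (Q2), (Q3) or sheaves, and we know of no earlier answer to (Q2) or (Q3). Several ingredients of our proof have older sources. Reserving different levels of one function for different requirements is familiar from \cite{RSW}. Keeping a cohomology class alive through infinitely many modifications is the method of Dranishnikov \cite{Dra}. The operations $\Sq_k$ are those that define the nilpotent filtration of unstable modules \cite{Sch}. That stalks fail on the Hilbert cube itself is \cite[Counterexample 6.5.4.8]{HTT}.

\section{Definitions}

This section recalls the notions from dimension theory and sheaf theory that we need. It also contains the general lemmas on which the construction rests.

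\subsection{Definition of weak infinite-dimensionality and property C}

Let $X$ be a compactum. A \emph{partition} between disjoint closed subsets $A$ and $B$ is a closed subset whose complement is the disjoint union of two open sets, one containing $A$ and the other $B$.

\begin{ddd}
We call $X$ weakly infinite-dimensional if for every sequence $(A_l,B_l)_{l\ge0}$ of pairs of disjoint closed subsets there are partitions $L_l$ between $A_l$ and $B_l$ with $\bigcap_l L_l=\emptyset$. Otherwise we call $X$ strongly infinite-dimensional.
\end{ddd}

\begin{ddd}
A sequence $(\cU_l)_{l\geq0}$ of finite open covers of $X$ is inessential if there are families $\cV_l$ of pairwise disjoint open sets such that every member of $\cV_l$ lies in a member of $\cU_l$ and $\bigcup_l\cV_l$ covers $X$. We say that $X$
\begin{enumerate}
\item has property C if every such sequence is inessential;
\item is an $m$-C-space if every sequence with $|\cU_l|\le m$ for all $l$ is inessential;
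\item has property $\mathrm{C}_{\bm}$, for a sequence $\bm=(m_l)_{l\ge0}$, if every sequence with $|\cU_l|\le m_l$ for all but finitely many $l$ is inessential.
\end{enumerate}
\end{ddd}

If $m_l\to\infty$, then property $\mathrm C_{\bm}$ implies that $X$ is an $m$-C-space for every $m$. The next lemma is standard.

\begin{lem}\label{lem:wid}
A $2$-C-space is weakly infinite-dimensional.
\end{lem}

\begin{proof}
Choose open sets $O_l\supseteq A_l$ and $O_l'\supseteq B_l$ with disjoint closures. Let $\cU_l$ consist of the complements of these two closures, and choose families $\cV_l$ as in the definition. Let $V_l$ be the union of the members of $\cV_l$ that meet $O_l$, and let $V_l'$ be the union of the other members. The open sets $O_l\cup V_l$ and $O_l'\cup V_l'$ are disjoint. The complement $L_l$ of their union is a partition between $A_l$ and $B_l$, and it misses every member of $\cV_l$. Hence $\bigcap_lL_l=\emptyset$.
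\end{proof}

\subsection{Localization and finitariness}

From now on all spaces are locally compact, Hausdorff and second countable, and all cohomology has coefficients in $\F$. We write $\Shv(X)$ for the $\infty$-category of sheaves on $X$ with values in $D(\F)$, and $1$ for its unit. The associated cohomology $H^*$ is ordinary sheaf cohomology, which is \v{C}ech cohomology on compacta. We have $H^*_c(W)=\tilde H^*(W^+)$, where $W^+$ is the one-point compactification. We use three classical facts; see \cite{Bre}.

\begin{enumerate}
\item (localization) For $Z$ closed in $W$ there is a long exact sequence
\[
\cdots\to H^*_c(W\setminus Z)\to H^*_c(W)\to H^*_c(Z)\to\cdots\ .
\]
\item (finitariness) For an inverse sequence of compacta, $H^*(\lim_t X_t)\cong\colim_t H^*(X_t)$.
\item (base change) If all fibres of a map $\pi:W\to W'$ have vanishing $H_c^*$, then $H^*_c(W)=0$.
\end{enumerate}
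The third fact follows from the Leray spectral sequence, since the ordinary sheaves $R^q\pi_!\F$ have zero stalks.

For an open inclusion $j:U\to X$ we put $h(U):=j_!1$. This is the idempotent coalgebra that \cite{BV}, following \cite{Aok}, attaches to $U$. We have $h(\emptyset)\simeq0$ and $h(U)\otimes h(V)\simeq h(U\cap V)$. If $i$ is the inclusion of the complement of $U$, then every $G$ in $\Shv(X)$ sits in a cofibre sequence
\begin{equation}\label{eq:loc}
h(U)\otimes G\to G\to i_*i^*G\ .
\end{equation}
For compact $X$, homotopy classes of morphisms $1\to\Sigma^dh(U)$ are the elements of $H^d(X,X\setminus U)$. The following is the usual cup-length estimate in this language.

\begin{lem}\label{lem:cover}
Let $F_1,\dots,F_r$ be closed subsets covering $X$. Let $\psi_k:G_{k-1}\to G_k$, for $1\le k\le r$, be morphisms in $\Shv(X)$ such that $\psi_k$ restricts to zero on $F_k$. Then $\psi_r\circ\dots\circ\psi_1\simeq0$.
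\end{lem}

\begin{proof}
Put $U_k:=X\setminus F_k$. By \eqref{eq:loc} and adjunction, $\psi_k$ factors through $h(U_k)\otimes G_k\to G_k$. By induction the composite factors through $h(U_1)\otimes\dots\otimes h(U_r)\otimes G_r$. This object is zero, because $U_1\cap\dots\cap U_r=\emptyset$.
\end{proof}

\subsection{Cohomology operations and depth}

Here we measure how far a space is from being an iterated suspension, and we determine what this implies for polynomial cohomology classes.

The Steenrod squares act on the reduced \v{C}ech cohomology of pointed compacta. They are natural, commute with suspension, satisfy the Cartan formula, and $\Sq^i$ vanishes on classes of degree less than $i$; see \cite{SE}. In particular they act on $H^*_c$ and commute with the two maps displayed in the localization sequence. For a class $c$ of degree $e$ we put $\Sq_kc:=\Sq^{e-k}c$, which is zero if $k>e$.

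\begin{ddd}
A space $W$ has depth at least $d$ if $\Sq_k$ vanishes on $H^*_c(W)$ for all $0\le k<d$.
\end{ddd}

Every product $W\times\R^d$ has depth at least $d$. Indeed, a class of degree $e$ is the $d$-fold suspension of a class of degree $e-d$, and $\Sq^{e-k}$ kills the latter when $k<d$.

\begin{lem}\label{lem:cube}
Let $g=(g_1,\dots,g_d):W\to\R^d$ be continuous. Then
\[
N:=\{(w,y)\in W\times[-1,1]^d\ :\ |g_k(w)-y_k|<1\text{ for all }k\}
\]
has depth at least $d$.
\end{lem}

\begin{proof}
The part of $N$ over $g^{-1}(0)$ is the closed subset $N_0=g^{-1}(0)\times(-1,1)^d$. If $g_k(w)\neq0$, then the $k$-th factor of the fibre of $N$ over $w$ is empty or a half-open interval. So this fibre has vanishing $H_c^*$, and base change gives $H^*_c(N\setminus N_0)=0$. By localization, restriction is an isomorphism $H_c^*(N)\to H^*_c(N_0)$. It commutes with the squares, and $N_0$ has depth at least $d$.
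\end{proof}

\begin{ddd}
Let $w=(d_1,\dots,d_L)$ be a finite word of positive integers. A space $W$ has pattern $w$ if there are closed subsets
\[
W=Z_0\supseteq Z_1\supseteq\dots\supseteq Z_L=\emptyset
\]
such that $Z_{k-1}\setminus Z_k$ has depth at least $d_k$ for every $k$.
\end{ddd}

\begin{rem}\label{rem:pattern}
The empty space has every pattern. A finite topological sum of spaces of pattern $w$ has pattern $w$. If an open subset of $W$ has pattern $w$ and its complement has pattern $w'$, then $W$ has the concatenated pattern $ww'$.
\end{rem}

Let $A:=\F[u_1,u_2,\dots]$, where $u_i$ has degree $2$ and total square $u_i+u_i^2$. For a sequence $b=(b_i)_{i\geq1}$ of positive integers, let $J(b)\subseteq A$ be the ideal generated by the powers $u_i^{b_i}$.

\begin{lem}\label{lem:algebra}
Let $j\geq1$ and $n\ge b_1+\dots+b_j$. Assume that for every $i>j$ the number $b_i$ is a power of $2$ with $b_i\geq 2n$. Put
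\[
b_i':=b_i\quad\text{for }i\le j\ ,\qquad b_i':=b_i/2\quad\text{for }i>j\ .
\]
If $c\in A$ is homogeneous and $\Sq_kc\in J(b)$ for all $k<2n$, then $c\in J(b')$.
\end{lem}

\begin{proof}
Put $\Lambda:=\F[v]/(v^n)$ and $R:=\Lambda\otimes A/J(b)$. The monomials $u^\gamma$ with $\gamma_i<b_i$ for all $i$ form a $\Lambda$-basis of $R$. Consider the ring homomorphism
\[
\Phi:A\to R\ ,\qquad u_i\mapsto u_i(u_i+v)\ .
\]
The Cartan formula gives $\Phi(c)=\sum_{l\geq0}v^l\,\Sq_{2l}c$. So $\Phi(c)=0$ by assumption, and it suffices to show that $\ker\Phi=J(b')$.

For $i\le j$ the element $\Phi(u_i^{b_i'})$ is a multiple of $u_i^{b_i}$. For $i>j$ the number $b_i'$ is a power of $2$ with $b_i'\geq n$, so
\[
\Phi(u_i^{b_i'})=u_i^{b_i}+v^{b_i'}u_i^{b_i'}=0\ .
\]
Thus $J(b')\subseteq\ker\Phi$.

Now let $S$ be a non-empty finite set of exponents $\alpha$ with $\alpha_i<b_i'$ for all $i$. We must show that $\sum_{\alpha\in S}\Phi(u^\alpha)\ne0$. Choose $\alpha\in S$ such that $\sum_{i>j}\alpha_i$ is maximal and, subject to this, $\sum_{i\le j}\alpha_i$ is minimal. We compute the coefficient of the basis element
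\[
\mu:=\prod_{i\le j}u_i^{\alpha_i}\prod_{i>j}u_i^{2\alpha_i}\ .
\]
In every monomial of $\Phi(u^{\beta})$ the exponent of $u_i$ lies between $\beta_i$ and $2\beta_i$. So if $\beta\in S$ contributes to $\mu$, then $\beta_i\geq\alpha_i$ for $i>j$ and $\beta_i\le\alpha_i$ for $i\le j$. The choice of $\alpha$ forces $\beta=\alpha$. The coefficient of $\mu$ is therefore $v^{\alpha_1+\dots+\alpha_j}$. This is non-zero, since $\alpha_1+\dots+\alpha_j<n$.
\end{proof}

\subsection{Stalks}

Following \cite{BV}, we say that sheaves are \emph{stalk-determined on $X$} if the stalk functors on $\Shv(X)$ are jointly conservative. This holds when $X$ is hypercomplete: apply the conservativity of stalks for sheaves of spaces to the objects $\Omega^\infty\Sigma^nG$. We now give a criterion for its failure and draw the consequences in dimension theory.

\begin{prop}\label{prop:criterion}
Let $X$ be a compactum with maps $\xi_i:X\to\CP^{k_i}$ for $i\geq1$, where $k_i\geq1$. Let $u_i\in H^2(X)$ be the pull-back of the generator along $\xi_i$. Assume that $u_1\cdots u_r\neq0$ for every $r$. Then:
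\begin{enumerate}
\item Sheaves are not stalk-determined on $X$.
\item $X$ does not have property C.
\item There is an open light surjection $\tilde X\to X$ from a strongly infinite-dimensional compactum.
\end{enumerate}
\end{prop}

\begin{proof}
For Assertion 1, consider
\[
G:=\colim\bigl(1\xrightarrow{u_1}\Sigma^21\xrightarrow{u_2}\Sigma^41\xrightarrow{u_3}\cdots\bigr)
\]
in $\Shv(X)$. All transition maps vanish on stalks, so all stalks of $G$ are zero. Since $X$ is compact, global sections preserve colimits \cite{Vol}. Hence $H^0(X,G)\cong\colim_rH^{2r}(X)$. The image of the unit in this colimit is non-zero by assumption, so $G\not\simeq0$.

For Assertion 2, let $\cU_{i-1}$ be the pull-back along $\xi_i$ of the cover of $\CP^{k_i}$ by its standard affine charts. Suppose that families $\cV_l$ exhibit this sequence as inessential. By compactness there are closed sets $F_1,\dots,F_r$ covering $X$ such that $F_i$ lies in the union of the members of $\cV_{i-1}$. Each $F_i$ is a finite disjoint union of compact sets, and $\xi_i$ maps each of these into a contractible chart. So $u_i$ vanishes on $F_i$. Lemma \ref{lem:cover} gives $u_1\cdots u_r=0$, a contradiction.

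We turn to Assertion 3. Regard $\CP^{k_i}$ as the space of non-zero binary forms of degree $k_i$ up to scalars. The projection
\[
\{(P,t)\in\CP^{k_i}\times\CP^1:P(t)=0\}\to\CP^{k_i}
\]
is surjective with finite fibres. It is open, because roots depend continuously on coefficients. Pulling back the product of these projections to $X$ yields an open surjection
\[
\tilde X:=\{(x,(t_i)_i)\in X\times(\CP^1)^{\N}:\xi_i(x)(t_i)=0\text{ for all }i\}\to X\ .
\]
Its fibres are products of finite sets, so they are zero-dimensional.

It remains to prove that $\tilde X$ is strongly infinite-dimensional. View the square $[-1,1]^2$ as a subset of $\mathbb C\subseteq\CP^1$, and put $K:=X\times([-1,1]^2)^{\N}$. Let $z_1,z_2,\dots:K\to[-1,1]$ be the real and imaginary parts of the $t_i$. Let $V_i\subseteq K$ be the closed subset defined by $\xi_i(x)(t_i)=0$. Then $T:=\bigcap_iV_i$ is a closed subset of $\tilde X$.

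Suppose that the pairs $(T\cap\{z_l=-1\},\,T\cap\{z_l=1\})$ admit partitions $L_l$ in $\tilde X$ with empty intersection. By compactness $L_1\cap\dots\cap L_d=\emptyset$ for some $d$. For $l\le d$ choose a continuous function $\phi_l:T\to[-1,1]$ that agrees with $z_l$ where $|z_l|=1$ and has all its zeros in $L_l$. By the Tietze theorem we extend $\phi_l$ to $K$, still with $\phi_l=z_l$ where $|z_l|=1$. The map $\phi:=(\phi_1,\dots,\phi_d)$ has no zero on $T$. By compactness it has no zero on $V_1\cap\dots\cap V_r$ for some $r$. We can therefore cover $K$ by closed sets $F_0,F_1,\dots,F_r$ such that $\phi$ has no zero on $F_0$ and $F_i\cap V_i=\emptyset$ for $i\geq1$.

On $F_i$, evaluation at $t_i$ is a nowhere vanishing section of the line bundle $\xi_i^*\mathcal O(1)$. Hence $u_i$ vanishes on $F_i$.

Put $\partial K:=\bigcup_{l\le d}\{|z_l|=1\}$. Let $\theta\in H^d(K,\partial K)$ be the pull-back along $(z_1,\dots,z_d)$ of the generator of $H^d([-1,1]^d,\partial[-1,1]^d)$. The linear homotopy from $(z_1,\dots,z_d)$ to $\phi$ is a homotopy of maps of pairs. On $F_0$ the map $\phi$ avoids the origin, so it deforms radially into the boundary of the cube. Hence $\theta$ vanishes on $(F_0,F_0\cap\partial K)$.

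Apply Lemma \ref{lem:cover} to $\theta:1\to\Sigma^dh(K\setminus\partial K)$ followed by the multiplications with $u_1,\dots,u_r$. We get $\theta\, u_1\cdots u_r=0$. But multiplication by $\theta$ is an isomorphism $H^*(X)\to H^{*+d}(K,\partial K)$ by the K\"unneth formula. This contradicts the assumption.
\end{proof}

\section{The main result}

In this section we construct the compactum of Theorem \ref{thm:intro} and show that Proposition \ref{prop:criterion} applies to it. We fix a sequence $\bm=(m_l)_{l\geq0}$ of integers $m_l\geq2$.

\subsection{The compactum $X$}

We first choose numerical parameters by recursion. Put $a_1:=2$. Given $a_1,\dots,a_j$, put
\[
n_j:=a_1+\dots+a_j\ .
\]
Let $P_j$ be the set of the $2n_j$ smallest positive integers outside $P_1\cup\dots\cup P_{j-1}$, and put
\[
e_j:=\prod_{l\in P_j}m_l\ ,\qquad c_j:=\sum_{k=1}^j3^{k-1}e_k\ .
\]
Then choose a power $a_{j+1}$ of $2$ such that
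\begin{equation}\label{eq:growth}
a_{j+1}\geq 2^{c_j+1}n_j\ .
\end{equation}
Our ambient space is the compactum
\[
\Omega:=\prod_{i\geq1}\CP^{a_i-1}\times[-1,1]^{\N}\ .
\]
By finitariness $H^*(\Omega)=A/J(a)$, where $a=(a_i)_{i\ge1}$.

Choose a sequence $f_1,f_2,\dots$ that is dense in the Banach space $C(\Omega,\R)$ and consists of functions depending on finitely many coordinates. Every non-empty open subset of $C(\Omega,\R)$ contains $f_j$ for infinitely many $j$.

\begin{ddd}
A task consists of an integer $j\geq1$, called its type, and a family $(g_{l,k})$ of terms of the sequence $f_1,f_2,\dots$, indexed by $l\in P_j$ and $1\le k\le m_l$.
\end{ddd}

There are countably many tasks, and we number them $s=1,2,\dots$. We write $j(s)$ and $g^s_{l,k}$ for the data of task $s$. By recursion on $s$ we choose pairwise distinct coordinate functions $y^s_{l,k}$ of the factor $[-1,1]^\N$, with the same indices as the $g^s_{l,k}$, subject to the following condition.

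\begin{itemize}
\item[($*$)] None of the following functions depends on any of the coordinates $y^s_{l,k}$: the functions $f_1,\dots,f_{j(s)}$, the functions $g^s_{l',k'}$, and the functions $f_{j(s')}$, $g^{s'}_{l',k'}$, $y^{s'}_{l',k'}$ for $s'<s$.
\end{itemize}
This is possible because ($*$) excludes only finitely many coordinates.

The intervals $I_s:=(2^{-s},2^{1-s})\subseteq(0,1)$ are pairwise disjoint. We define open subsets of $\Omega$ by
\[
E_s:=f_{j(s)}^{-1}(I_s)\ ,\qquad
N_s:=E_s\cap\bigcap_{l\in P_{j(s)}}\ \bigcup_{k=1}^{m_l}\bigl\{\,|g^s_{l,k}-y^s_{l,k}|<1\,\bigr\}\ .
\]
Note that $E_s\cap E_{s'}=\emptyset$ if $s\ne s'$ and $j(s)=j(s')$.

\begin{ddd}\label{def:X}
For $t\geq0$ we put $X_t:=\Omega\setminus\bigcup_{s\le t}N_s$, and we define $X:=\bigcap_{t}X_t$.
\end{ddd}

\subsection{Properties of $X$}

We start with the covering property, for which the sets $N_s$ were designed.

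\begin{prop}\label{prop:Cm}
The compactum $X$ has property $\mathrm C_{\bm}$.
\end{prop}

\begin{proof}
Let $(\cU_l)_{l\ge0}$ be finite open covers of $X$ with $|\cU_l|\le m_l$ for all $l\geq l_0$, where $l_0\geq1$. List the members of $\cU_l$ as $U_{l,1},U_{l,2},\dots$. For $l\geq l_0$ we repeat members so that the list has length exactly $m_l$. Choose closed sets $F_{l,k}\subseteq U_{l,k}$ with $\bigcup_kF_{l,k}=X$. By Urysohn's lemma and density there are terms $g_{l,k}$ of the sequence $f_1,f_2,\dots$ such that
\[
g_{l,k}>1\ \text{ on }F_{l,k}\ ,\qquad g_{l,k}<-1\ \text{ on }X\setminus U_{l,k}\ .
\]
We can arrange that $g_{0,k}=f_{j_k}$, where the $j_k$ are pairwise distinct and so large that all elements of $P_{j_k}$ are at least $l_0$. Let $s_k$ be the task of type $j_k$ given by the functions $g_{l,k'}$ with $l\in P_{j_k}$.

We define continuous functions $\eta_{l,k}:X\to[-1,1]$ as follows. Let $\eta_{0,k}$ be a constant with value in $I_{s_k}$. For $l\in P_{j_k}$ put $\eta_{l,k'}:=y^{s_k}_{l,k'}$. This is unambiguous, because the sets $P_{j_k}$ are disjoint. For all other $l$ put $\eta_{l,k}:=0$. Let $\cV_l$ consist of the open sets
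\[
V_{l,k}:=\{x\in X:\ g_{l,k}(x)>\eta_{l,k}(x)\text{ and }g_{l,k'}(x)<\eta_{l,k'}(x)\text{ for all }k'<k\}\ .
\]
For fixed $l$ these are pairwise disjoint, and $V_{l,k}\subseteq U_{l,k}$.

Suppose that $x\in X$ lies in none of the $V_{l,k}$. For each $l$ there is a least $k$ with $g_{l,k}(x)\geq\eta_{l,k}(x)$, since the $F_{l,k}$ cover $X$. As $x\notin V_{l,k}$, equality holds for this $k$. The case $l=0$ gives $x\in E_{s_k}$ for some $k$. The cases $l\in P_{j_k}$ then give $x\in N_{s_k}$. This contradicts $x\in X$.
\end{proof}

Next we study the deleted set, beginning with a single task. We write $(d)^e$ for the word consisting of $e$ copies of the letter $d$.

\begin{lem}\label{lem:onetask}
Let $s$ be a task of type $j$. Let $C\subseteq E_s$ be locally closed, and assume that membership in $C$ does not depend on the coordinates $y^s_{l,k}$. Then $C\cap N_s$ has pattern $(2n_j)^{e_j}$.
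\end{lem}

\begin{proof}
We omit the superscript $s$. For $x\in C\cap N_s$ and $l\in P_j$, let $\beta_x(l)$ be the least $k$ with $|g_{l,k}(x)-y_{l,k}(x)|<1$. There are $e_j$ possible functions $\beta_x$, and we order them lexicographically. Every $x$ has a neighbourhood in $C\cap N_s$ on which $\beta_{x'}(l)\le\beta_x(l)$ for all $l$. So the sets $\{x:\beta_x\le\beta\}$ are open in $C\cap N_s$. It therefore suffices to show that each stratum $\{x:\beta_x=\beta\}$ has depth at least $2n_j$.

This stratum is the subset of
\[
C_\beta:=C\cap\bigcap_{l\in P_j}\ \bigcap_{k<\beta(l)}\{\,|g_{l,k}-y_{l,k}|\geq1\,\}
\]
on which $|g_{l,\beta(l)}-y_{l,\beta(l)}|<1$ for all $l\in P_j$. By the assumption on $C$ and by ($*$), neither $C_\beta$ nor the functions $g_{l,\beta(l)}$ depend on the $2n_j$ coordinates $y_{l,\beta(l)}$. Hence $C_\beta=W\times[-1,1]^{2n_j}$ for a locally compact space $W$, and Lemma \ref{lem:cube} applies.
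\end{proof}

The point of the next proposition is that its bound does not depend on the number $t$ of tasks.

\begin{prop}\label{prop:pattern}
For every $t\geq1$ the space $\Omega\setminus X_t$ has a pattern in the letters $2n_1,2n_2,\dots$ in which the letter $2n_j$ occurs at most $3^{j-1}e_j$ times.
\end{prop}

\begin{proof}
Let $j_{\max}$ be the largest type among the tasks $1,\dots,t$. Let $w_{j_{\max}+1}$ be the empty word, and for $j\le j_{\max}$ define
\[
w_j:=w_{j+1}\,(2n_j)^{e_j}\,w_{j+1}\,w_{j+1}\ .
\]
For $j\le j_{\max}$ the letter $2n_j$ occurs $3^{j-1}e_j$ times in $w_1$. We prove the following claim by descending induction on $j$. Its case $j=1$, $W=\Omega$, $p=0$, $q=t$ is the proposition.

\emph{Claim.} Let $0\le p\le q\le t$. Let $W$ be the preimage of a locally closed subset of $\R^{j-1}$ under $(f_1,\dots,f_{j-1})$. Assume that $W\cap E_s=\emptyset$ whenever $p<s\le q$ and $j(s)<j$. Then $W\cap(X_p\setminus X_q)$ has pattern $w_j$.

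The set $X_p\setminus X_q$ lies in the union of the $E_s$ with $p<s\le q$. So for $j=j_{\max}+1$ the space in question is empty, and the claim holds.

Let $j\le j_{\max}$, and let $S$ be the set of tasks $s$ of type $j$ with $p<s\le q$. The sets $W_s:=W\cap E_s$ for $s\in S$ are open in $W$ and pairwise disjoint. Let $W_0$ be the complement of their union in $W$. All these sets are preimages of locally closed sets under $(f_1,\dots,f_j)$. The induction hypothesis shows that $W_0\cap(X_p\setminus X_q)$ has pattern $w_{j+1}$.

For $s\in S$ we split $W_s\cap(X_p\setminus X_q)$ into the three pieces
\[
W_s\cap(X_p\setminus X_{s-1})\ ,\qquad W_s\cap X_{s-1}\cap N_s\ ,\qquad W_s\cap(X_s\setminus X_q)\ .
\]
The first piece is open, and the second is open in the complement of the first. The set $W_s$ misses $E_{s'}$ for every other task $s'$ of type $j$. So the induction hypothesis applies to the first and third pieces, and both have pattern $w_{j+1}$. By ($*$), membership in $W_s\cap X_{s-1}$ does not depend on the coordinates $y^s_{l,k}$. Hence the second piece has pattern $(2n_j)^{e_j}$ by Lemma \ref{lem:onetask}.

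By Remark \ref{rem:pattern}, the open subset $\bigsqcup_{s\in S}W_s\cap(X_p\setminus X_q)$ of $W\cap(X_p\setminus X_q)$ has pattern $w_{j+1}(2n_j)^{e_j}w_{j+1}$. Its complement has pattern $w_{j+1}$. The same remark now proves the claim.
\end{proof}

\begin{prop}\label{prop:survive}
For every $r$, the class $u_1\cdots u_r$ is non-zero in $H^*(X)$.
\end{prop}

\begin{proof}
By finitariness it suffices to prove this in $H^*(X_t)$ for every $t\geq1$. Proposition \ref{prop:pattern} provides closed subsets
\[
\Omega=Z_0\supseteq Z_1\supseteq\dots\supseteq Z_L=X_t
\]
and indices $j_1,\dots,j_L$ such that $Z_{k-1}\setminus Z_k$ has depth at least $2n_{j_k}$. Each value $j$ occurs at most $3^{j-1}e_j$ times among the $j_k$.

Put $b^{0}:=a$, and obtain $b^k$ from $b^{k-1}$ by halving all entries with index $i>j_k$. The first entry always equals $2$. For $i\geq2$ the $i$-th entry is halved at most $c_{i-1}$ times. By \eqref{eq:growth}, it always remains a power of $2$ and satisfies
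\begin{equation}\label{eq:bounds}
2n_{i-1}\le b^k_i\le a_i\ .
\end{equation}
Since the sequence $(n_j)_j$ is increasing, the assumptions of Lemma \ref{lem:algebra} on $b$, $j$ and $n$ hold for $b=b^{k-1}$, $j=j_k$ and $n=n_{j_k}$. In this case $b'=b^k$.

Let $K_k$ be the kernel of $A\to H^*(Z_k)$. We show by induction that $K_k\subseteq J(b^k)$. For $k=0$ the two ideals are equal. Let $c\in K_k$ be homogeneous. By localization, the image of $c$ in $H^*(Z_{k-1})$ comes from $H^*_c(Z_{k-1}\setminus Z_k)$. This space has depth at least $2n_{j_k}$, so
\[
\Sq_lc\in K_{k-1}\subseteq J(b^{k-1})\qquad\text{for all }l<2n_{j_k}\ .
\]
Lemma \ref{lem:algebra} gives $c\in J(b^k)$, which completes the induction.

All entries of $b^L$ are at least $2$ by \eqref{eq:bounds}. Hence $u_1\cdots u_r$ does not lie in $J(b^L)$, and so it does not lie in $K_L$.
\end{proof}

\subsection{Proofs of the main theorems}

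\begin{theorem}\label{thm:main}
The compactum $X$ of Definition \ref{def:X} has the following properties:
\begin{enumerate}
\item It has property $\mathrm C_{\bm}$ and is weakly infinite-dimensional.
\item Sheaves are not stalk-determined on $X$, and $X$ is not hypercomplete.
\item It does not have property C.
\item It is the image of a strongly infinite-dimensional compactum under an open light map.
\end{enumerate}
\end{theorem}

\begin{proof}
Proposition \ref{prop:Cm} gives property $\mathrm C_\bm$. Since $m_l\geq2$ for all $l$, the space $X$ is a $2$-C-space, and Lemma \ref{lem:wid} completes the proof of the first assertion. By Proposition \ref{prop:survive}, the projections $X\to\CP^{a_i-1}$ satisfy the assumption of Proposition \ref{prop:criterion}. This yields the other three assertions.
\end{proof}

\begin{kor}
There is a compactum that is an $m$-C-space for every $m$, does not have property C, and is an open light image of a strongly infinite-dimensional compactum. In particular, the answers to (Q1), (Q2) and (Q3) are negative.
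\end{kor}

\begin{proof}
Apply Theorem \ref{thm:main} with $m_l:=l+2$.
\end{proof}

\begin{rem}
The covers that witness the failure of property C have $a_i$ members, and the proof needs these numbers to be unbounded. So the theorem does not decide whether every $2$-C-space is a $3$-C-space. Nor does it decide whether a product of two weakly infinite-dimensional compacta is weakly infinite-dimensional.
\end{rem}

\end{document}
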